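\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CM}{\mathcal M}
\newcommand{\CU}{\mathcal U}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}

\title{On the sets of ground states that can be selected\\ at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

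\begin{document}
\maketitle

\begin{abstract}
We determine all the sets of measures on which the equilibrium states of a Lipschitz potential can accumulate as the temperature goes to zero. They are exactly the non-empty compact connected sets of measures of maximal entropy of a subshift. In particular, a measure is a zero-temperature limit if and only if it has maximal entropy on its own support. The classification extends to lattice systems in any dimension, and to $C^\infty$ potentials for expanding maps and transitive Anosov systems.

Every selection compatible with these constraints is reached from any given potential by a uniformly small perturbation which keeps the maximizing measures. Every such selection also occurs when the Aubry set is a prescribed non-wandering subshift of finite type with positive entropy. Finally, neither of the two convergences, of the measure and of the subaction, implies the other.
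\end{abstract}

\section{Introduction}

\subsection{Background}

Let $(X,\sigma)$ be a mixing subshift of finite type and let $A:X\to\R$ be Lipschitz. For each inverse temperature $\beta>0$, a unique invariant probability $\mu_{\beta A}$ maximizes $h_\mu+\beta\int A\,d\mu$. The accumulation points of these equilibrium states as $\beta\to+\infty$ are the \emph{ground states} of $A$. We denote their set by $\CG(A)$. The \emph{selection problem} is to describe it.

Three constraints are classical (see \cite{BLL,J}). A ground state maximizes the integral of $A$. It has the largest entropy among the measures which do so. And $\CG(A)$ is compact and connected. For a generic potential the first constraint leaves a single periodic measure \cite{Co}. When the first two leave several candidates, one looks for a further principle which decides between them.

For locally constant potentials the limit exists and can be computed \cite{Br,L1,CGU,JP}. Beyond that class, selection rules have been found for special families \cite{BLL2,BLM,L2,BGT}. Leplaideur and Mengue \cite{LM} considered the potentials whose Aubry set is of finite type. They identified the exponential rate of convergence of the pressure with the max-plus eigenvalue of a matrix of costs. For a family of Walters potentials they also proved that perturbations smaller than this rate change neither the selected measure nor the selected subaction.

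The limit may also fail to exist. This was found by van Enter and Ruszel \cite{vER} for continuous spins and by Chazottes and Hochman \cite{CH} for Lipschitz potentials. The latter also indicated how to make $\CG(A)$ non-convex. Coronel and Rivera-Letelier \cite{CRL} built potentials near which oscillation between two phases occurs along any given sequence of temperatures. Bissacot, Garibaldi and Thieullen \cite{BGT} obtained oscillation between two fixed points.

The result closest to ours is due to Gayral, Sablik and Taati \cite{GST}. They realize every compact connected $\Pi_2$-computable set of measures, \emph{up to an affine homeomorphism}, as the set of ground states of a finite-range model on $\Z^2$ with a specially designed alphabet; see \cite{GS} for the instability of such models. As far as we know, it was not known which sets $\CG(A)$ occur in a given system, nor even which single measures are zero-temperature limits.

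\bigskip
Our first result (Theorem \ref{A}) answers both questions: the three classical constraints are the only ones. Theorem \ref{B} shows that the same freedom is present near every potential. Theorem \ref{C} shows that it persists, in positive entropy, under the hypothesis of \cite{LM}. Theorem \ref{D} concerns subactions, and Theorem \ref{E} extends the classification to other systems.

\subsection{Settings and results}

Let $X\subseteq\CA^{\N}$ be the subshift of finite type given by an aperiodic matrix on a finite alphabet with $|\CA|\ge2$. We fix $\theta\in(0,1)$ and set $\dist(x,y)=\theta^{\min\{i\,:\,x_i\ne y_i\}}$. We write $S_nf$ for Birkhoff sums, and
\[\var_nf:=\sup\{|f(x)-f(y)|:\ \dist(x,y)\le\theta^n\}.\]
A \emph{modulus} is a sequence $\omega$ with $0<\omega_n\le\theta^n$. It defines a Banach space $\CF_\omega$ of Lipschitz functions, with norm $|f|_\infty+\sup_n\var_nf/\omega_n$. The $\alpha$-H\"older norm is $\|f\|_\alpha:=|f|_\infty+\sup_n\theta^{-\alpha n}\var_nf$.

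A \emph{subshift} is a non-empty compact set $Y\subseteq X$ with $\sigma Y\subseteq Y$. We denote by $\CM(Y)$ the set of its invariant probabilities, with the weak* topology, by $h(Y)$ its topological entropy, and we set
\[\CE(Y):=\{\mu\in\CM(Y):\ h_\mu=h(Y)\}.\]
The maximum of $\int A\,d\mu$ on $\CM(X)$ is $m(A)$, and $\CM_{max}(A)$ is the set of measures attaining it. A \emph{continuum} is a non-empty compact connected set.

\begin{maintheorem}\label{A}
A set $K\subseteq\CM(X)$ is equal to $\CG(A)$ for some Lipschitz potential $A$ if and only if it is a continuum contained in $\CE(Y)$ for some subshift $Y$.

More precisely, for every subshift $Y$, every continuum $K\subseteq\CE(Y)$ and every modulus $\omega$, there is $A\in\CF_\omega$ such that
\[\CM_{max}(A)=\CM(Y)\qquad\text{and}\qquad\CG(A)=K.\]
\end{maintheorem}

When $K$ is a single point we get the list of all zero-temperature limits.

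\begin{corollary}
An invariant probability $\mu$ is equal to $\lim_{\beta\to+\infty}\mu_{\beta A}$ for some Lipschitz potential $A$ if and only if $h_\mu$ is the topological entropy of the support of $\mu$.
\end{corollary}

\begin{remark}
Suppose that $Y$ has zero entropy and distinct ergodic measures $\nu_1,\nu_2,\dots$; the balanced sequences in the full $2$-shift are an example. The map $(s_i)\mapsto\sum_{i\ge1}2^{-i}(s_i\nu_{2i}+(1-s_i)\nu_{2i+1})$ embeds the Hilbert cube in $\CE(Y)$. Hence every metrizable continuum is homeomorphic to some $\CG(A)$.
\end{remark}

We turn to perturbations. The \emph{Ma\~n\'e potential} and the \emph{Aubry set} of $A$ are
\[S(x,y):=\lim_{\eps\to0}\sup\{S_nA(z)-n\,m(A):\ n\ge1,\ \sigma^nz=y,\ \dist(x,z)<\eps\}\]
and $\Omega(A):=\{x:S(x,x)=0\}$. The maximizing measures are those carried by $\Omega(A)$. For a subshift $C$ and $n\ge2$, let $C_{(n)}$ be the set of sequences whose words of length $n$ all occur in $C$. We call $C$ \emph{chain transitive} if every $C_{(n)}$ is irreducible. For instance, minimal subshifts are chain transitive.

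\begin{maintheorem}\label{B}
Let $A$ be any Lipschitz potential, with Aubry set $\Omega$. Let $K\subseteq\CE(\Omega)$ be a continuum and let $\eps>0$.
\begin{enumerate}
\item There is a Lipschitz function $B$, vanishing on $\Omega$ and with $|B|_\infty<\eps$, such that $\CM_{max}(A+B)=\CM_{max}(A)$ and $\CG(A+B)=K$.
\item Suppose that $K\subseteq\CM(C)$ for a chain transitive subshift $C\subseteq\Omega$ which is equal to $\Omega$ or is not of finite type. Then, given $\alpha\in(0,1)$, we can also require $\Omega(A+B)=\Omega$ and $\|B\|_\alpha<\eps$. If $\var_nA=o(\theta^n)$, this holds for $\alpha=1$ too.
\end{enumerate}
\end{maintheorem}

On a chain transitive subshift, the largest possible divergence is in fact the typical behaviour.

\begin{corollary}\label{generic}
Let $Y$ be chain transitive. Let $\mathcal P_Y$ be the complete metric space, for the Lipschitz norm, of the potentials $A\le0$ which vanish on $Y$ and satisfy $\var_nA=o(\theta^n)$. Then $\CG(A)=\CE(Y)$ for all $A$ in a dense $G_\delta$ subset of $\mathcal P_Y$.
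\end{corollary}

Next we recall the setting of \cite{LM}. Let $P(\beta A)$ be the pressure. Let $H_{\beta A}$ be the positive eigenfunction of the transfer operator $L_{\beta A}\psi(x)=\sum_{\sigma y=x}e^{\beta A(y)}\psi(y)$, normalized by $\max H_{\beta A}=1$. The family $\frac1\beta\log H_{\beta A}$, $\beta\ge1$, is relatively compact in $C(X)$. Its accumulation points as $\beta\to+\infty$ are \emph{calibrated subactions}, that is, Lipschitz solutions of $V(x)=\max_{\sigma y=x}(A+V)(y)-m(A)$.

Suppose that $A\le0$, that $m(A)=0$, and that $\Omega(A)$ is a disjoint union of irreducible subshifts of finite type $\Sigma_1,\dots,\Sigma_J$. Set $h=h(\Omega(A))$. The \emph{costs} are
\[a_{ij}:=\sup\{A(y)+S(x,y):\ y\in\sigma^{-1}\Sigma_i\setminus\Sigma_i\},\qquad x\in\Sigma_j.\]
By \cite[Section 3]{LM}, the limit $\gamma=\lim\frac1\beta\log(P(\beta A)-h)$ exists. Moreover, each accumulation point $V$ of $\frac1\beta\log H_{\beta A}$ takes a constant value $V_i$ on $\Sigma_i$, is determined by these values, and satisfies
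\begin{equation}\label{maxplus}
\max_j(V_j+a_{ij})=\begin{cases}V_i+\gamma&\text{if }h(\Sigma_i)=h,\\ V_i&\text{otherwise.}\end{cases}
\end{equation}

\begin{maintheorem}\label{C}
Let $\Omega\ne X$ be a finite disjoint union of irreducible subshifts of finite type, with $h(\Omega)>0$. For every continuum $K\subseteq\CE(\Omega)$ and every modulus $\omega$ there is a non-positive $A\in\CF_\omega$, with $m(A)=0$, such that:
\begin{enumerate}
\item $\Omega(A)=\Omega$ and $\CG(A)=K$;
\item $A$ is the limit in $\CF_\omega$ of a non-increasing sequence of locally constant potentials with Aubry set $\Omega$;
\item all the costs are equal to $-1$, and $\frac1\beta\log H_{\beta A}$ converges.
\end{enumerate}
\end{maintheorem}

Thus the subaction may converge while the measure does not. The opposite also happens.

\begin{maintheorem}\label{D}
On $X=\{0,1,2,3\}^{\N}$, for every modulus $\omega$ there is $A\in\CF_\omega$ such that $\mu_{\beta A}\to\delta_{0^\infty}$, while neither
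\[\frac1\beta\log\frac{H_{\beta A}(2^\infty)}{H_{\beta A}(0^\infty)}\qquad\text{nor}\qquad\frac1\beta\log\mu_{\beta A}([2]\cup[3])\]
has a limit as $\beta\to+\infty$.
\end{maintheorem}

Since $[2]\cup[3]$ is open and closed, these equilibrium states satisfy no large deviation principle with speed $\beta$. Such a principle holds when the maximizing measure is unique \cite{BLT}; see \cite{M} for its relation with the selection of a subaction.

Our last result concerns other systems. A subshift of $\CA^{\Z^d}$ is \emph{strongly irreducible} if there is $r\ge1$ with the following property: given two of its points and two subsets of $\Z^d$ at distance $>r$, some point of the subshift agrees with the first point on the first set and with the second point on the second set. We use the supremum norm on $\Z^d$ and the metric $\theta^{\min\{|v|\,:\,x_v\ne y_v\}}$. When equilibrium states are not unique, $\CG(A)$ is the set of all limits of equilibrium states of $\beta_nA$, with $\beta_n\to+\infty$.

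\begin{maintheorem}\label{E}
Let $X$ and $\CF$ be one of the following:
\begin{enumerate}
\item[(a)] a strongly irreducible subshift of finite type on $\Z^d$, with $\CF=\CF_\omega$;
\item[(b)] a closed connected manifold with a smooth expanding map, a transitive Anosov diffeomorphism or a transitive Anosov flow, with $\CF=C^\infty(X)$.
\end{enumerate}
For every H\"older potential $A$ there is a compact invariant set $Y$ such that $\CM_{max}(A)=\CM(Y)$ and $\CG(A)$ is a continuum in $\CE(Y)$, equal to $\CE(X)$ if $Y=X$.

Conversely, let $Y\ne X$ be compact and invariant and let $K\subseteq\CE(Y)$ be a continuum. There is $A\in\CF$ with $\CM_{max}(A)=\CM(Y)$ such that every family $(\mu_\beta)_{\beta>0}$ of equilibrium states of $\beta A$ accumulates exactly on $K$.
\end{maintheorem}

\subsection{Plan of the paper}

Section \ref{prelim} contains the known constraints on ground states and some facts on the Aubry set.

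In Section \ref{secA} we prove Theorem \ref{A}. The potential is a series of penalties with rapidly decreasing coefficients. This scheme of nested wells comes from \cite{vER,CRL}, and the idea of following a chain of measures through consecutive intervals of temperature is used in \cite{GST}. The main point here is the choice of the wells. Near \emph{any} invariant measure of $Y$ we build a subshift with \emph{strictly larger} entropy, in such a way that these subshifts accumulate on no invariant measure outside $\CM(Y)$.

Sections \ref{secB} to \ref{secE} contain the proofs of Theorems \ref{B} to \ref{E}. Theorem \ref{C} needs another mechanism, since an Aubry set of finite type is isolated and leaves no room for wells. We use a renewal argument instead.

\subsection{Motivations}

A first motivation is the search for a selection rule finer than entropy. For example, Chazottes and Hochman \cite[Section 4]{CH} asked whether the ground states can be found by maximizing the entropy of long marginals over $\CM_{max}(A)$. Theorem \ref{A} shows that no rule depending only on $\CM_{max}(A)$ determines $\CG(A)$, except when entropy alone already does.

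A second motivation is the program proposed in \cite{LM}: to prove convergence by approximating a potential with locally constant ones having the same Aubry set. By Theorem \ref{C}, such an approximation puts no restriction on the ground states in positive entropy, however fast the variations of the potential decay. We do not treat the case $h(\Omega)=0$ of that theorem. Theorem \ref{A} does apply to finite sets $Y$, but the potentials it produces may have a larger Aubry set.

\section{Auxiliary and preliminary results}\label{prelim}

\subsection{The classical constraints}

By a \emph{system} we mean a continuous action of $\N$, $\Z^d$ or $\R$ on a compact metric space $X$ for which $\mu\mapsto h_\mu$ is finite and upper semi-continuous. Invariant sets are non-empty, and for $\N$ invariance means forward invariance. The notation of the introduction extends to systems, with $h(Y)=\max_{\CM(Y)}h_\mu$. Recall that the entropy of a measure is the average of the entropies of its ergodic components. We metrize $\CM(X)$ by
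\[D(\mu,\nu)=\sum_{i\ge1}2^{-i}\Big|\int f_i\,d\mu-\int f_i\,d\nu\Big|,\]
where $(f_i)$ is dense in the unit ball of $C(X)$. The function $D$ is jointly convex.

\begin{lemma}[see \cite{J,GST}]\label{constraints}
For a continuous potential $A$ on a system, $\CG(A)$ is a continuum. Its elements belong to $\CM_{max}(A)$ and have maximal entropy in that set.
\end{lemma}

\begin{proof}
If $\mu$ is an equilibrium state of $\beta A$ and $\nu\in\CM_{max}(A)$, then $h_\mu\ge h_\nu+\beta(m(A)-\int A\,d\mu)$. As entropy is bounded and upper semi-continuous, this gives the second assertion.

Consider the pairs $(\beta,\mu)$ with $\beta$ in a compact interval and $\mu$ an equilibrium state of $\beta A$. They form a compact set which projects onto the interval with convex fibres, so this set is connected. Hence the equilibrium states with $\beta\ge n$ form a connected set. The closures of these sets are decreasing continua with intersection $\CG(A)$.
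\end{proof}

\subsection{Maximizing measures on a lattice}

Let $\Sigma\subseteq\CA^{\Z^d}$ be a strongly irreducible subshift of finite type, with constant $r$. Set $Q_L=\{0,\dots,L-1\}^d$ and $S_Lf=\sum_{v\in Q_L}f\circ\sigma^v$. A H\"older function is Lipschitz for another value of $\theta$, and then $|f(x)-f(y)|\le\mathrm{Lip}(f)\sum_{v:\,x_v\ne y_v}\theta^{|v|}$. We also have $\sum_{u\in Q_L,\,v\notin Q_L}\theta^{|u-v|}=O(L^{d-1})$. Therefore there is a constant $C_f$ such that
\begin{equation}\label{hamming}
|S_Lf(x)-S_Lf(y)|\le C_f\,(t+L^{d-1})
\end{equation}
whenever $x$ and $y$ differ at no more than $t$ sites of $Q_L$.

The next lemma goes back to Schrader \cite{S}; see also \cite{GT}.

\begin{lemma}\label{subord}
If $A:\Sigma\to\R$ is H\"older, then $\CM_{max}(A)=\CM(Y)$ for some subshift $Y$.
\end{lemma}

\begin{proof}
If $x,x'\in\Sigma$ differ at finitely many sites, set $\Delta(x,x')=\sum_v[A(\sigma^vx')-A(\sigma^vx)]$. If these sites lie in $Q_L$, then $\Delta(x,x')=S_LA(x')-S_LA(x)+O(L^{d-1})$. Let $Y$ be the set of points $x$ such that $\Delta(x,x')\le0$ for all such $x'$. It is invariant under the shifts. Recall that $L^{-d}\max S_LA\to m(A)$.

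Let $x\notin Y$. Since $\Sigma$ is of finite type, there are $c>0$ and patterns $u,u'$ on a large cube $Q$, with $x\in[u]$, such that replacing $u$ by $u'$ in any $z\in[u]$ gives a point $z'\in\Sigma$ with $\Delta(z,z')\ge c$. In particular $Y$ is closed. Pack $Q_L$ with disjoint translates of $Q$, and make the replacement successively in each of those where a given point shows $u$. Integrating with respect to an invariant $\mu$ and letting $L\to\infty$, we get $m(A)\ge\int A\,d\mu+c\,\mu([u])/|Q|$. Thus maximizing measures are carried by $Y$.

Conversely, let $y\in Y$ and $x\in\Sigma$. Some $y'\in\Sigma$ agrees with $y$ outside $Q_L$, and with $x$ at all but $O(L^{d-1})$ sites of $Q_L$. From $\Delta(y,y')\le0$ and \eqref{hamming} we get $S_LA(x)\le S_LA(y)+O(L^{d-1})$. So every measure in $\CM(Y)$ is maximizing.
\end{proof}

\subsection{The Aubry set}

Here $X$ is the one-sided shift of the introduction. Replacing $A$ by $A+V-V\circ\sigma-m(A)$, where $V$ is a calibrated subaction, we may assume that $A\le0$ and $m(A)=0$. This changes neither the equilibrium states, nor the maximizing measures, nor the Aubry set. The equation for $V$ gives $\var_nV\le\var_{n+1}A+\var_{n+1}V$ for $n\ge1$, hence $\var_nV\le\sum_{j>n}\var_jA$. So the condition $\var_nA=o(\theta^n)$ is preserved as well.

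\begin{lemma}\label{aubry}
Let $A\le0$ be Lipschitz with $m(A)=0$, and let $\Omega=\Omega(A)$.
\begin{enumerate}
\item A point $x$ is in $\Omega$ if and only if there are periodic points $p_i\to x$, of periods $n_i$, with $S_{n_i}A(p_i)\to0$.
\item $\Omega$ is a subshift, $\sigma\Omega=\Omega$, $A=0$ on $\Omega$, and $\CM_{max}(A)=\CM(\Omega)$.
\item If $A'\le0$ is Lipschitz, vanishes on $\Omega$ and satisfies $|\CA|^n\var_nA'\to0$, then $\Omega\subseteq\Omega(A')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a word of length $n\ge1$ and let $s\ge1$. The sequence $ux$ has the same first $s$ symbols as $x$ if and only if $u^\infty$ does. In that case $ux$ and $u^\infty$ are simultaneously admissible and agree on $n+s$ symbols, so their sums $S_nA$ differ by $O(\theta^s)$. This proves item 1.

By item 1, $\Omega$ is closed and $A$ vanishes on it. Moreover, every accumulation point of the orbits of the $p_i$ is in $\Omega$, which gives $\sigma\Omega=\Omega$. Maximizing measures are supported in $\Omega$ by \cite[Theorem 3.15]{BLL}. This proves item 2.

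Fix $x\in\Omega$ and $n\ge2$. For large $i$, the point $p_i$ lies in $\Omega_{(n)}$ and starts with $x_0\dots x_{n-1}$. So this word lies on a closed path of the overlap graph of the $n$-words of $\Omega$, and hence on one of length at most $|\CA|^n$. That path gives a periodic point within $\theta^n$ of $x$, along whose orbit the sum of $A'$ is at least $-|\CA|^n\var_nA'$. Item 3 follows from item 1 applied to $A'$.
\end{proof}

\subsection{Tours of a continuum and scales of temperature}\label{tours}

Let $K\subseteq\CM(X)$ be a continuum. A \emph{tour} of $K$ is a sequence $(\xi_n)_{n\ge1}$ in $K$ which accumulates at every point of $K$ and satisfies $D(\xi_n,\xi_{n+1})\to0$. Tours exist. Indeed, by connectedness there is for each $j$ a finite $1/j$-dense chain in $K$, with steps smaller than $1/j$, from a fixed base point to itself, and we can concatenate these chains.

Given a tour, let $\CU_n$ be the open set of measures at distance $<1/n$ from the segment $[\xi_n,\xi_{n+1}]$. If $\beta_n\uparrow+\infty$ and $\mu_\beta\in\CU_n$ for all $\beta\in[\beta_n,\beta_{n+1}]$, then $(\mu_\beta)$ accumulates exactly on $K$.

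\begin{lemma}\label{scales}
Given $\eta_n>0$ and $\bar\eps_n\in(0,1]$, there are $\eps_n\in(0,\bar\eps_n]$ and $\beta_n\uparrow+\infty$ such that
\[\beta\eps_n\ge\frac1{\eta_n}\quad\text{and}\quad\beta\sum_{j\ge n+2}\eps_j\le\frac{\eta_n}2\qquad\text{for all }\beta\in[\beta_n,\beta_{n+1}].\]
\end{lemma}

\begin{proof}
Choose $\eps_1,\beta_1,\eps_2,\beta_2,\dots$ in this order, with $\beta_n\eps_n\ge1/\eta_n$, $\beta_{n+1}\ge\beta_n+1$, $\eps_{n+1}\le\eps_n/2$ and $\beta_{n+1}\eps_{n+2}\le\eta_n/4$.
\end{proof}

The lemma says nothing about $\beta\eps_{n+1}$. Our estimates will therefore have to be uniform in that parameter.

\section{Proof of Theorem \ref{A}}\label{secA}

\subsection{Prescribing the ground states from a collar}\label{subcollar}

In this subsection $X$ is any system. We call \emph{rich} a Fr\'echet space $\CF$, continuously embedded in $C(X)$, such that every closed set is the zero set of a non-negative element of $\CF$. On a closed manifold, $C^\infty(X)$ is rich. On a subshift, $\CF_\omega$ is rich: add, with small positive coefficients, the indicator functions of the cylinders which miss the closed set.

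\begin{definition}
A compact invariant set $W$ \emph{improves} a measure $\xi$ if, for every neighbourhood $\CU$ of $\xi$, there is a compact invariant set $Z\subseteq W$ with
\[\CM(Z)\subseteq\CU\qquad\text{and}\qquad h(Z)>h_\xi.\]
Let $Y$ be compact and invariant and let $K\subseteq\CM(Y)$. A \emph{collar} for $(Y,K)$ is a sequence of compact invariant sets $W_1\supseteq W_2\supseteq\dots\supseteq Y$ such that each $W_n$ improves each measure in $K$, and $W_\infty:=\bigcap_nW_n$ satisfies $\CM(W_\infty)=\CM(Y)$.
\end{definition}

\begin{proposition}\label{realize}
Let $K\subseteq\CE(Y)$ be a continuum, let $(W_n)$ be a collar for $(Y,K)$ and let $\CF$ be rich. Every neighbourhood of $0$ in $\CF$ contains a function $A_1\le0$, with zero set $W_\infty$, which has the following property. For every continuous $A_0\le0$ vanishing on $W_1$, the potential $A=A_0+A_1$ satisfies $\CM_{max}(A)=\CM(Y)$, and every family $(\mu_\beta)_{\beta>0}$ of equilibrium states of $\beta A$ accumulates exactly on $K$.
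\end{proposition}

Fix a tour $(\xi_n)$ of $K$ and set $h=h(Y)$. We choose inductively compact invariant sets $Z_n\subseteq W_n$, with entropies $h_n$, such that
\[h_1>h_2>\dots>h\qquad\text{and}\qquad D(\nu,\xi_n)<1/n\ \text{ for all }\nu\in\CM(Z_n).\]
This is possible because $h_{\xi_n}=h<h_{n-1}$, so that $\{\nu:h_\nu<h_{n-1}\}$ is a neighbourhood of $\xi_n$. Set
\[F_n:=W_\infty\cup\bigcup_{j\ge n}Z_j.\]
Since $Z_j\subseteq W_j$, these invariant sets are compact and decrease to $W_\infty$. An ergodic measure on $F_n$ is carried by $W_\infty$, hence by $Y$, or by some $Z_j$ with $j\ge n$. Therefore
\begin{equation}\label{top2}
\nu\in\CM(F_n)\text{ ergodic},\ h_\nu\ge h_{n+1}\quad\Longrightarrow\quad\nu\in\CM(Z_n)\cup\CM(Z_{n+1}).
\end{equation}
Choose $g_n\in\CF$ with $0\le g_n\le1$ and zero set $F_n$.

\begin{lemma}\label{window}
For each $n$ there is $\eta_n>0$ with the following property. Let $\psi$ and $R$ be continuous, with $\psi=0$ on $F_n$, $\psi\ge g_n/\eta_n$ and $|R|_\infty\le\eta_n$. Then, for every $t\ge0$, all the equilibrium states of $-\psi-tg_{n+1}+R$ belong to $\CU_n$.
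\end{lemma}

\begin{proof}
Suppose not. Then, for each $i$, there are $\psi_i,R_i,t_i$ satisfying the hypotheses with $1/i$ in place of $\eta_n$, and a corresponding equilibrium state $\mu_i\notin\CU_n$. We may assume that $\mu_i\to\mu\notin\CU_n$ and $t_i\to t\in[0,+\infty]$. For every $\nu\in\CM(F_n)$,
\begin{equation}\label{compare}
h_{\mu_i}-i\int g_n\,d\mu_i-t_i\int g_{n+1}\,d\mu_i\ \ge\ h_\nu-t_i\int g_{n+1}\,d\nu-\frac2i.
\end{equation}
For $\nu\in\CE(Z_{n+1})$ the right-hand side is $h_{n+1}-2/i$. As entropy is bounded and upper semi-continuous, we get $\mu\in\CM(F_n)$ and $h_\mu\ge h_{n+1}$.

If $t=+\infty$, the same inequality gives $\mu\in\CM(F_{n+1})$. Since $h(F_{n+1})=h_{n+1}$, almost every ergodic component of $\mu$ has entropy $h_{n+1}$.

If $t<+\infty$, then \eqref{compare} shows that $\mu$ maximizes $h_\nu-t\int g_{n+1}\,d\nu$ on $\CM(F_n)$. The maximum is at least $h_{n+1}$, and almost every ergodic component of $\mu$ attains it. So these components have entropy at least $h_{n+1}$.

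In both cases, by \eqref{top2}, $\mu$ is a convex combination of a measure on $Z_n$ and a measure on $Z_{n+1}$. Hence $\mu\in\CU_n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
Choose $\bar\eps_n$ so small that $A_1:=-\sum_n\eps_ng_n$ converges in $\CF$, to an element of the given neighbourhood, whenever $0<\eps_n\le\bar\eps_n$. Take $\eps_n$ and $\beta_n$ from Lemma \ref{scales}. Both $A_1$ and $A$ are non-positive with zero set $W_\infty$, so $\CM_{max}(A)=\CM(Y)$. For $\beta\in[\beta_n,\beta_{n+1}]$ we have $\beta A=-\psi-tg_{n+1}+R$, where
\[\psi=-\beta A_0+\beta\sum_{j\le n}\eps_jg_j,\qquad t=\beta\eps_{n+1},\qquad R=-\beta\sum_{j\ge n+2}\eps_jg_j.\]
By Lemma \ref{window}, every equilibrium state of $\beta A$ is in $\CU_n$. We conclude as in Subsection \ref{tours}.
\end{proof}

\begin{remark}
The numbers $\beta_n$ only need to be large at the moment they are chosen. This gives two refinements.

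First, we may take them in any given unbounded set. The equilibrium states then accumulate on all of $K$ along that set, as in the sensitive dependence of \cite{CRL}.

Second, given a function $\rho(\beta)\to0$, we may require $\rho\le\eta_n/2$ on $[\beta_n,+\infty)$. Any continuous $B_\beta$ with $|B_\beta|_\infty\le\rho(\beta)$ is then absorbed in $R$. So the equilibrium states of the perturbed family $\beta A+B_\beta$, of the kind studied in \cite{LM}, also accumulate exactly on $K$.
\end{remark}

\subsection{Existence of collars}

We now work in a strongly irreducible subshift of finite type $\Sigma\subseteq\CA^{\Z^d}$, with constant $r$. Theorem \ref{A} only needs the case $d=1$ and $\phi=0$ of the next statement.

\begin{proposition}\label{collar}
Let $Y\ne\Sigma$ be a subshift. There are subshifts $W_1\supseteq W_2\supseteq\dots\supseteq Y$, with $\CM(W_\infty)=\CM(Y)$, which have the following property. For every $n$, every $\xi\in\CM(Y)$, every neighbourhood $\CU$ of $\xi$ and every H\"older function $\phi$, there are a subshift $Z\subseteq W_n$ with $\CM(Z)\subseteq\CU$ and a measure $\nu\in\CM(Z)$ with
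\[h_\nu+\int\phi\,d\nu>h_\xi+\int\phi\,d\xi.\]
In particular, $(W_n)$ is a collar for $(Y,\CM(Y))$.
\end{proposition}

We glue typical blocks, as in the proof of entropy density \cite{EKW}. This alone may lose entropy. To gain some, we insert a pattern forbidden in $Y$, a device familiar from the study of entropy minimality (see \cite{QT}). Insertions with small density $\rho$ cost $O(\rho)$, whereas the choice of their positions brings an entropy of order $\rho\log(1/\rho)$.

\begin{proof}
\textbf{Step one: the sets $W_n$.} Fix a pattern $w$ on a cube $Q_a$ which occurs in $\Sigma$ but not in $Y$. Set $b=a+2r$ and $c=dr+2^db$. Say that a site $v$ is \emph{$\ell$-bad} for $x$ if the pattern of $x$ on $v+Q_\ell$ does not occur in $Y$. Let $W_n$ be the set of $x\in\Sigma$ such that, for all $1\le\ell\le s\le n$, each translate of $Q_s$ contains at most $c\,\ell s^{d-1}$ sites which are $\ell$-bad.

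These sets are decreasing subshifts containing $Y$. For $\mu\in\CM(W_\infty)$, the probability that the origin is $\ell$-bad is at most $c\ell/s$ for every $s\ge\ell$, so it is zero. Thus $\CM(W_\infty)=\CM(Y)$.

\medskip
\textbf{Step two: the constants.} Fix $n,\xi,\CU,\phi$. There are $\delta>0$ and a finite set $\Phi\ni\phi$ of H\"older functions such that $\CU$ contains every $\nu$ with $|\int f\,d\nu-\int f\,d\xi|<\delta$ for all $f\in\Phi$. Let $C=\max_{f\in\Phi}C_f$, with $C_f$ as in \eqref{hamming}, and let $\kappa=(a+b)^d|\CA|^{b^d}$. Choose $N\ge2n+b$ so large that
\[\Lambda:=\frac{Cb^d}{(2N)^d}<\delta\qquad\text{and}\qquad\Gamma:=\frac{\log(N^d/\kappa)}{(2N)^d}>\Lambda.\]
Then choose $\eps>0$ with $\Lambda+3\eps<\delta$ and $\Lambda+6\eps<\Gamma$.

\medskip
\textbf{Step three: typical blocks.} Apply the law of large numbers to the ergodic decomposition of $\xi$. We get ergodic measures $\nu_i\in\CM(Y)$, indexed by $i\in\Z/p\Z$, such that
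\[\frac1p\sum_ih_{\nu_i}>h_\xi-\eps,\qquad\Big|\frac1p\sum_i\int f\,d\nu_i-\int f\,d\xi\Big|<\eps\quad(f\in\Phi).\]
Let $L$ be a large multiple of $2N$. Let $Y_i$ be the set of $y\in Y$ with $|L^{-d}S_Lf(y)-\int f\,d\nu_i|<\eps$ for all $f\in\Phi$. Let $T_i$ be the set of patterns on $Q_L$ of the points of $Y_i$. Bounding the entropy of the law of the pattern on $Q_L$, we get
\[L^dh_{\nu_i}\le\log2+\log|T_i|+(1-\nu_i(Y_i))L^d\log|\CA|.\]
By the ergodic theorem $\nu_i(Y_i)\to1$. So $\log|T_i|\ge L^d(h_{\nu_i}-\eps)$ for large $L$.

\medskip
\textbf{Step four: inserting $w$.} Divide $Q_L$ into \emph{cells} $2Nj+Q_{2N}$. Take $u\in T_i$, and in each cell choose a \emph{box} $v+Q_b$ with $v\in2Nj+Q_N$. Each box lies in its cell, and distinct boxes are at distance $>2n$. By strong irreducibility, some pattern $u'$ of $\Sigma$ on $Q_L$ agrees with $u$ outside the boxes and shows $w$ at the centre of each box. Fix one such $u'$ for each choice of $u$ and of the boxes. Let $T_i'$ be the set of patterns so obtained.

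Let us count the choices which lead to a given $u'$. In each cell, select one occurrence of $w$ in $u'$ contained in that cell. It must meet the box of the cell, because $w$ does not occur in $u$. This leaves at most $(a+b)^d$ positions for the box, and at most $|\CA|^{b^d}$ possibilities for $u$ inside it. Hence
\[|T_i'|\ge|T_i|\,(N^d/\kappa)^{(L/2N)^d}=|T_i|\,e^{\Gamma L^d}.\]

\textbf{Step five: the subshift $Z$.} Call \emph{blocks} the cubes $(L+r)j+Q_L$, $j=(j_1,\dots,j_d)\in\Z^d$. They are separated by \emph{corridors}, which are slabs of width $r$. Let $Z_0$ be the set of $x\in\Sigma$ whose pattern on the block of index $j$ belongs to $T'_{j_1\bmod p}$, for all $j$. It has finitely many translates, and their union $Z$ is a subshift. By strong irreducibility and compactness, the patterns on the blocks can be chosen independently. So, for large $L$,
\[h(Z)\ge\frac1{p(L+r)^d}\sum_i\log|T_i'|>h_\xi+\Gamma-3\eps.\]

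A pattern of $T_i'$ differs from a point of $Y_i$ at no more than $b^d(L/2N)^d$ sites of $Q_L$. Let $x\in Z_0$ and $f\in\Phi$. By \eqref{hamming}, the average of $f(\sigma^vx)$ over $v\in(L+r)j+Q_{L+r}$ is within $\eps+\Lambda+O(1/L)$ of $\int f\,d\nu_{j_1\bmod p}$. Averaging over $j$, we get for large $L$
\[\Big|\int f\,d\nu-\int f\,d\xi\Big|<\Lambda+3\eps\qquad\text{for all }\nu\in\CM(Z),\ f\in\Phi.\]
Thus $\CM(Z)\subseteq\CU$. Since $\Gamma>\Lambda+6\eps$, any $\nu\in\CE(Z)$ satisfies the required inequality.

It remains to check that $Z\subseteq W_n$. Let $x\in Z_0$, let $\ell\le s\le n$ and let $Q$ be a translate of $Q_s$. The windows $v+Q_\ell$, $v\in Q$, lie in a cube of side $2n$. This cube meets at most one corridor in each direction, at most $2^d$ blocks, and at most one box in each block. If the window of $v$ meets no corridor and no box, then $v$ is not $\ell$-bad. Each box lies in a slab of width $b$, and a slab of width $t$ meets the windows of at most $(t+\ell-1)s^{d-1}\le t\ell s^{d-1}$ sites of $Q$. So at most $(dr+2^db)\ell s^{d-1}$ sites of $Q$ are $\ell$-bad.
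\end{proof}

\subsection{End of the proof of Theorem \ref{A}}

By a \emph{coding} we mean a continuous surjection $\pi:\wt X\to X$, defined on an invertible system, which commutes with the dynamics and satisfies $h_{\pi_*\nu}=h_\nu$ for every invariant $\nu$. Invariant measures lift through factor maps, so $\pi_*\CM(\wt Z)=\CM(\pi\wt Z)$ for every compact invariant set $\wt Z$. In particular entropy is upper semi-continuous on $\CM(X)$, and $X$ is a system.

\begin{lemma}\label{coding}
Let $\pi:\wt X\to X$ be a coding.
\begin{enumerate}
\item If $\CM_{max}(A\circ\pi)=\CM(\wt Y)$, then $\CM_{max}(A)=\CM(\pi\wt Y)$.
\item If $(\wt Y,\CM(\wt Y))$ has a collar for every compact invariant $\wt Y\ne\wt X$, then $(Y,\CM(Y))$ has a collar for every compact invariant $Y\ne X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from the lifting of measures. For item 2, let $\wt Y\ne\wt X$ be the set of points whose whole orbit lies in $\pi^{-1}Y$. It carries every lift of a measure of $\CM(Y)$. Let $(\wt W_n)$ be a collar for it, and set $W_n=Y\cup\pi\wt W_n$. By compactness $W_\infty=Y\cup\pi\wt W_\infty$, so $\CM(W_\infty)=\CM(Y)$. Given $\xi\in\CM(Y)$ and a neighbourhood $\CU$, choose $\wt Z\subseteq\wt W_n$ for a lift of $\xi$ and the neighbourhood $\pi_*^{-1}\CU$. Then $Z=\pi\wt Z$ satisfies $\CM(Z)\subseteq\CU$ and $h(Z)>h_\xi$.
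\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The two-sided shift given by the same aperiodic matrix is strongly irreducible, and its projection onto $X$ is a Lipschitz coding. If $A$ is Lipschitz, Lemmas \ref{subord} and \ref{coding} give a subshift $Y$ with $\CM_{max}(A)=\CM(Y)$. By Lemma \ref{constraints}, $\CG(A)$ is a continuum in $\CE(Y)$.

Conversely, let $K\subseteq\CE(Y)$ be a continuum. If $Y=X$, then $K$ consists of the Parry measure and we take $A=0$. Otherwise $(Y,K)$ has a collar, by Proposition \ref{collar} and Lemma \ref{coding}. We apply Proposition \ref{realize} with $\CF=\CF_\omega$ and $A_0=0$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{secB}

We assume that $A\le0$ and $m(A)=0$. If $\Omega$ is an irreducible subshift of finite type, then $\CE(\Omega)$ is a single measure and $B=0$ works. We exclude this case. So $\Omega\ne X$, and in item 2 the subshift $C$ is not of finite type. In both items we first flatten $A$ on a collar and then apply Proposition \ref{realize}.

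\subsection{Perturbations in the supremum norm}

Let $(W_n)$ be a collar for $(\Omega,K)$. The integral of $A$ is zero for every measure in $\CM(W_\infty)=\CM(\Omega)$, so $\frac1NS_NA\to0$ uniformly on $W_\infty$. Fix $N$ such that $\bar A:=\frac1NS_NA>-\eps/2$ on $W_\infty$. By compactness this holds on some $W_n$. Dropping the first terms of the collar, we may assume that it holds on $W_1$.

The function $A_0:=\min(\bar A+\eps/2,0)$ is Lipschitz, vanishes on $W_1$, and satisfies $0\le A_0-\bar A\le\eps/2$. Take a Lipschitz $A_1$ from Proposition \ref{realize} with $|A_1|_\infty<\eps/2$, and set $B=A_0-\bar A+A_1$. Then $B=0$ on $\Omega$ and $|B|_\infty<\eps$. The potential $A+B$ differs from $A_0+A_1$ by the coboundary $A-\bar A$. This proves item 1.

\subsection{Perturbations in H\"older norms}

For each $n\ge2$, $C$ is a proper subshift of the irreducible subshift of finite type $C_{(n)}$. We claim that $C_{(n)}$ improves every measure in $\CM(C)$.

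If $C_{(n)}$ is mixing, this follows from Proposition \ref{collar} and Lemma \ref{coding}. In general, let $p$ be its period and let $C^0$ be one of its cyclic classes. Then $(C^0,\sigma^p)$ is conjugate to a mixing subshift of finite type, in which $C\cap C^0$ is a proper subshift. The map $\nu\mapsto\frac1p\sum_{i<p}\sigma^i_*\nu$ is a homeomorphism from its invariant measures onto $\CM(C_{(n)})$ which divides entropy by $p$. So it suffices to take $Z=\bigcup_{i<p}\sigma^iZ^0$, where $Z^0\subseteq C^0$ is given by the mixing case.

Now fix a large $n$. By the claim, $W_j:=\Omega\cup C_{(n+j)}$ is a collar for $(\Omega,K)$, with $W_\infty=\Omega$. Let $A_0(x)$ be the maximum of $A$ on the cylinder $[x_0\dots x_{n-1}]$. Then $A_0\le0$ is locally constant and vanishes on $W_1$. We have $0\le A_0-A\le\var_nA$ and $\var_j(A_0-A)\le\var_{\max(j,n)}A$. Hence
\[\|A_0-A\|_\alpha\le2\sup_{j\ge n}\theta^{-\alpha j}\var_jA,\]
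which is smaller than $\eps/2$ for large $n$, under either hypothesis on $\alpha$.

Take $A_1\in\CF_\omega$ from Proposition \ref{realize}, with $\omega_j=(\theta/|\CA|)^j$ and $\|A_1\|_\alpha<\eps/2$. Set $B=A_0-A+A_1$. The potential $A+B=A_0+A_1$ has the required maximizing measures and ground states. It is non-positive and its zero set is $\Omega$. By items 2 and 3 of Lemma \ref{aubry}, its Aubry set is $\Omega$. This ends the proof of Theorem \ref{B}.\qed

\begin{proof}[Proof of Corollary \ref{generic}]
The potentials with zero set $Y$ and $\CG(A)=\CE(Y)$ are dense in $\mathcal P_Y$. If $Y$ is not of finite type, this is the construction above, with $Y$ in place of both $\Omega$ and $C$ and with $K=\CE(Y)$. If $Y$ is of finite type, $\CE(Y)$ is a single measure and it suffices to add a small element of $\mathcal P_Y$ with zero set $Y$.

These potentials are characterized by countably many conditions. First, $A<0$ on each cylinder disjoint from $Y$. Second, for each $n$ and each set $\CU$ of a countable basis which meets $\CE(Y)$, we have $\mu_{\beta A}\in\CU$ for some $\beta>n$. As $A\mapsto\mu_{\beta A}$ is continuous, each condition is open.
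\end{proof}

\section{Proof of Theorem \ref{C}}\label{secC}

Write $\Omega=\Sigma_1\cup\dots\cup\Sigma_J$ and $h=h(\Omega)>0$, with $h(\Sigma_j)=h$ exactly for $j\le k$. Then $\CE(\Omega)$ is the simplex spanned by the Parry measures $\mu_1,\dots,\mu_k$ of these components.

After a higher block recoding, $X$ is the set of infinite paths of edges in a strongly connected graph. The $\Sigma_j$ correspond to strongly connected subgraphs $G_j$ with no common vertex. Our potential will be a series of locally constant functions with arbitrarily small coefficients, so the recoding does not affect the statement.

\subsection{Loops and entrance measures}

Call \emph{defect} an edge which belongs to no $G_j$. Since $\Omega\ne X$ there is one; we fix it and call it $*$. Let $r$ be the number of vertices, and set
\[A_0(x):=-\one_{\{x_0=*\}}-2\cdot\one_{\{x_r\text{ is a defect and }*\,\notin\{x_0,\dots,x_{2r}\}\}}.\]
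A \emph{loop} is a closed path $\ell=\ell_0\dots\ell_{|\ell|-1}$ with $\ell_0=*$ and no other edge equal to $*$. Its \emph{core} is the path $\ell_{r+1}\dots\ell_{|\ell|-r-1}$, which is empty if $|\ell|\le2r+1$. If the core contains $b(\ell)$ defects, then
\[S_{|\ell|}A_0=-1-2b(\ell)\qquad\text{on the cylinder }[\ell\,*].\]
A non-empty core without defects lies in a single $G_j$. We then say that the loop has \emph{type $j$}.

For a vertex $v$ of $G_j$, let $\alpha_j(v)$ be the number of paths of length $r$ which avoid $*$ and go from the end of $*$ to $v$. Let $\alpha_j'(v)$ be the number of those which go from $v$ to the origin of $*$. A shortest path from the end of $*$ to $G_j$ avoids $*$, has length $<r$ and can be continued inside $G_j$. So the vector $\alpha_j$ is not zero, and similarly $\alpha_j'$ is not zero.

Let $j\le k$. Let $M_j$ be the adjacency matrix of $G_j$, and let $\Pi_j$ be the spectral projection for its simple eigenvalue $e^h$; it has positive entries. Let $u$ be a non-empty path in $G_j$ from $v$ to $v'$. For $q>0$, the sum of $e^{-(h+q)|\ell|}$ over the loops of type $j$ whose core begins with $u$ is
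\[\Psi_u(q)=\alpha_j(v)\,e^{-(h+q)(2r+1+|u|)}\big[(I-e^{-h-q}M_j)^{-1}\alpha_j'\big](v').\]
This function has at most a simple pole at $q=0$, with residue
\[\lambda_j([u]):=\alpha_j(v)\,e^{-h(2r+1+|u|)}(\Pi_j\alpha_j')(v').\]
Therefore
\begin{equation}\label{residue}
q\,\Psi_u(q)\to\lambda_j([u])\quad\text{and}\quad-q^2\,\Psi_u'(q)\to\lambda_j([u])\qquad\text{as }q\downarrow0.
\end{equation}
Since $M_j\Pi_j=e^h\Pi_j$, the formula for $\lambda_j$ defines a non-zero finite measure on $\Sigma_j$. It has no atom, because $h>0$.

\subsection{Tuning the entrances}

Fix a tour $(\xi_n)$ of $K$. Let $E_j^0$ be the set of points of $\Sigma_j$ whose initial vertex $v$ has $\alpha_j(v)>0$. For $j\le k$ we choose open and closed subsets $E_j^0\supseteq E_j^1\supseteq\cdots$ of $\Sigma_j$, with positive measure, such that
\[\xi_n':=\frac{\sum_{j\le k}\lambda_j(E_j^n)\,\mu_j}{\sum_{j\le k}\lambda_j(E_j^n)}\qquad\text{satisfies}\qquad D(\xi_n',\xi_n)<\frac1n\quad(n\ge1).\]
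This is possible because $\lambda_j$ has no atom: the measures of the open and closed subsets of $E_j^{n-1}$ are dense in $[0,\lambda_j(E_j^{n-1})]$. Note that $[\xi_n',\xi_{n+1}']\subseteq\CU_n$.

Choose $s_1<s_2<\cdots$ such that each $E_j^n$ is a union of cylinders of length $s_n$. Set $g_n(x)=1$ if the following three conditions hold, and $g_n(x)=0$ otherwise:
\begin{itemize}
\item $x_0=*$;
\item none of $x_1,\dots,x_r$ is $*$;
\item $x_{r+1}\dots x_{r+s_n}$ is a path in some $G_j$, $j\le k$, whose cylinder misses $E_j^n$.
\end{itemize}
The function $g_n$ is locally constant. It takes a constant value $g_n(\ell)$ on each $[\ell\,*]$, this value being $0$ when $|\ell|\le r+s_n$.

\begin{lemma}\label{window2}
For each $n$ there is $\eta_n>0$ with the following property. Let $\phi=\beta A_0-\sum_{i\ge1}t_ig_i$ be Lipschitz, with all $t_i\ge0$. If $\beta\ge1/\eta_n$, $t_n\ge1/\eta_n$ and $\sum_{i\ge n+2}t_i\le\eta_n$, then $\mu_\phi\in\CU_n$.
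\end{lemma}

\begin{proof}
Consider a sequence of such potentials along which $\beta\to+\infty$, $t_n\to+\infty$ and $\sum_{i\ge n+2}t_i\to0$. We may assume that $e^{-t_{n+1}}\to\tau\in[0,1]$ and $\mu_\phi\to\mu$. It suffices to prove that $\mu\in[\xi_n',\xi_{n+1}']$. All limits below are taken along this sequence.

\medskip
\textbf{Step one: the pressure.} Set $q=P(\phi)-h$. The potential $\phi$ vanishes on $\Omega\ne X$ and its only equilibrium state has full support, so $q>0$. From
\[h+q\le h_{\mu_\phi}+\beta\int A_0\,d\mu_\phi\]
we get $\int A_0\,d\mu=0$. So $\mu$ gives no mass to $[*]$, and then no mass to any defect: it is carried by $\Omega$. The same inequality and upper semi-continuity give $h_\mu=h$ and $q\to0$. Hence $\mu=\sum_{j\le k}\mu(\Sigma_j)\mu_j$.

\medskip
\textbf{Step two: the renewal formula.} For a loop $\ell$, set
\[w(\ell)=e^{-\sum_it_ig_i(\ell)},\qquad p(\ell)=e^{-\beta(1+2b(\ell))}\,w(\ell)\,e^{-(h+q)|\ell|}.\]
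The eigenmeasure $\nu$ of $L_\phi$ satisfies $\nu(\ell E)=p(\ell)\nu(E)$ for every Borel set $E\subseteq[*]$. It is equivalent to $\mu_\phi$, so almost every point of $[*]$ returns to $[*]$, and $\sum_\ell p(\ell)=1$. It follows that the restriction of $\nu$ to $[*]$ is invariant under the first return map. By ergodicity it is proportional to the restriction of $\mu_\phi$. Kac's formula then gives
\begin{equation}\label{kac}
\mu_\phi(\{x_0\in G_j\})\ge\frac{\sum_{\ell\text{ of type }j}(|\ell|-2r-1)\,p(\ell)}{\sum_\ell|\ell|\,p(\ell)}.
\end{equation}

\textbf{Step three: the main loops.} Let $\ell$ have type $j\le k$ and a core beginning with a path $u$ of length $s_{n+1}$. This excludes only finitely many loops of type $j$. Uniformly in $\ell$, the weight $w(\ell)$ tends to $1$ if the cylinder of $u$ in $\Sigma_j$ lies in $E_j^{n+1}$, to $\tau$ if it lies in $E_j^n\setminus E_j^{n+1}$, and to $0$ otherwise. Set
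\[c_j:=\tau\lambda_j(E_j^n)+(1-\tau)\lambda_j(E_j^{n+1})>0.\]
By \eqref{residue},
\begin{equation}\label{mainloops}
qe^\beta\sum_{\text{type }j}p(\ell)\to c_j\qquad\text{and}\qquad q^2e^\beta\sum_{\text{type }j}|\ell|\,p(\ell)\to c_j.
\end{equation}
Since $\sum p(\ell)=1$, the first limit shows that $\liminf qe^\beta>0$.

\medskip
\textbf{Step four: the other loops.} The sum of $|\ell|e^{-h|\ell|}$ over the loops with empty core or of type $j>k$ is finite. So these loops contribute $O(q^2)$ to $q^2e^\beta\sum|\ell|p(\ell)$.

A core with $b\ge1$ defects is made of these defects and of $b+1$ paths without defects, possibly empty. The sum of $e^{-(h+q/2)|u|}$ over all paths $u$ without defects is $O(1/q)$. Moreover $|\ell|e^{-q|\ell|/2}\le2/q$. Hence, for a constant $C$ depending only on the graphs,
\[q^2e^\beta\sum_{b(\ell)\ge1}|\ell|\,p(\ell)\le C\sum_{b\ge1}\Big(\frac{Ce^{-2\beta}}q\Big)^b.\]
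This tends to $0$ because $\liminf qe^\beta>0$.

Now \eqref{kac} and \eqref{mainloops} give $\mu(\Sigma_j)\ge c_j/\sum_ic_i$ for every $j\le k$. Both sides add up to $1$, so equality holds. By the definition of $c_j$, the measure $\mu$ is a convex combination of $\xi_n'$ and $\xi_{n+1}'$.
\end{proof}

\subsection{End of the proof of Theorem \ref{C}}

Take $\eps_n$ and $\beta_n$ from Lemma \ref{scales}, with $\bar\eps_n$ so small that
\[A:=A_0-\sum_n\eps_ng_n\]
converges in $\CF_\omega$. By Lemma \ref{window2}, $\mu_{\beta A}\in\CU_n$ for $\beta\in[\beta_n,\beta_{n+1}]$. So $\CG(A)=K$.

Let $A'$ be $A$ or a partial sum of the series. Then $A'\le A_0\le0$ and $A'=0$ on $\Omega$. As periodic points are dense in $\Omega$, Lemma \ref{aubry} gives $\Omega\subseteq\Omega(A')$. Conversely, $A_0$ vanishes on the invariant set $\Omega(A')$. So the points of this set do not contain $*$, and have no defect at a position $\ge r$. Since $\sigma\Omega(A')=\Omega(A')$, they have no defect at all. Thus $\Omega(A')=\Omega$, and items 1 and 2 are proved.

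We compute the costs. Let $x\in\Sigma_j$ and $y\in\sigma^{-1}\Sigma_i\setminus\Sigma_i$, so that $y_0$ is a defect. Let $\sigma^nz=y$, with $z$ so close to $x$ that $z_0,\dots,z_r$ are in $G_j$. Then $n>r$. Either $*$ occurs among $z_0,\dots,z_n$, or it does not occur in $z$ and $A_0(\sigma^{n-r}z)=-2$. In both cases $S_{n+1}A(z)\le-1$. So $a_{ij}\le-1$.

For the reverse inequality, pick $y'\in\bigcap_nE_i^n$ if $i\le k$, and $y'\in E_i^0$ otherwise. Let $z$ follow $x$ for as long as we wish, and then move inside $G_j$ to a vertex where $\alpha_j'>0$. Let it continue with $r$ edges different from $*$, the edge $*$, again $r$ edges different from $*$, and finally $y'$. Along the orbit of $z$, the potential is $-1$ at the edge $*$ and $0$ elsewhere. Taking for $y$ the shift of $z$ which starts at its last defect, we get $a_{ij}\ge-1$.

So all the costs are $-1$. By \eqref{maxplus}, the values $V_1,\dots,V_k$ are equal, and $V_i=\max_jV_j-1$ for $i>k$. This determines $V$ up to a constant, which is fixed by $\max V=0$. Hence $\frac1\beta\log H_{\beta A}$ converges.\qed

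\section{Proof of Theorem \ref{D}}\label{secD}

Set $X_1=\{0,1\}^\N$, $X_2=\{2,3\}^\N$, $U_1=[0]\cup[1]$ and $U_2=[2]\cup[3]$. Let $A_0(x)=-1$ if exactly one of $x$ and $\sigma x$ is in $U_1$, and $A_0(x)=0$ otherwise. We consider
\[A=A_0-\sum_{j\ge1}a_j\one_{\{x_0=x_j=1\}}-\sum_{j\ge1}a_j'\one_{\{x_0=x_j=3\}}.\]
The coefficients will be positive, and so small that $A\in\CF_\omega$ and $\sum_jj(a_j+a_j')\le\delta$, where $\delta$ is a small absolute constant. The ergodic maximizing measures are then $\delta_{0^\infty}$ and $\delta_{2^\infty}$.

Let $P_i(\beta)$ be the pressure of the restriction of $\beta A$ to $X_i$, and set
\[\Theta(\beta):=e^{\beta/2}\,(P_1(\beta)-P_2(\beta)).\]
We shall make $P_2$ come exponentially close to $P_1$ infinitely often, without reaching it.

\subsection{Choice of the coefficients}

\begin{lemma}\label{touch}
The coefficients can be chosen so that, for some $\beta_0\le\beta_0^*<\beta_1\le\beta_1^*<\cdots$ tending to infinity,
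\[\Theta\ge1\text{ on }[\beta_0,+\infty),\qquad\Theta(\beta_n^*)\le3,\qquad\Theta(\beta_n)\ge e^{2\beta_n/5}-1.\]
\end{lemma}

\begin{proof}
Let $h_j$ be the entropy of the set of binary sequences in which no two symbols $1$ are at distance $\le j$. These sets are strictly decreasing irreducible subshifts of finite type, so $h_0>h_1>\cdots$. If exactly $a_1,\dots,a_j$ are non-zero, then $P_1(\beta)$ is non-increasing and tends to $h_j$. The same holds for $P_2$ and the $a'_j$.

Start with a small $a_1'>0$. Suppose that $a_j$ has been chosen for $j\le2n$ and $a_j'$ for $j\le2n+1$. Let $\Theta_n$ be the function obtained when the other coefficients are zero. Since $h_{2n}>h_{2n+1}$, we can choose $\beta_n\ge10+n$, larger than $\beta_{n-1}^*$ if $n\ge1$, such that $\Theta_n(\beta)\ge e^{2\beta/5}$ for all $\beta\ge\beta_n$.

For $s\in[0,1]$, let $\Theta^s$ be the function obtained by adding the coefficients
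\[a_{2n+1}=a_{2n+2}=(1-s)\eps,\qquad a'_{2n+2}=a'_{2n+3}=s\eps.\]
We take $\eps>0$ as small as the conditions on $A$ require, and so small that $|\Theta^s-\Theta_n|\le2^{-n-1}$ on $[0,\beta_n]$ for all $s$. Set $f(s)=\inf_{\beta\ge\beta_n}\Theta^s(\beta)$.

We have $\Theta^1\ge\Theta_n$, so $f(1)>2$. For $s=0$, the difference $P_1-P_2$ tends to $h_{2n+2}-h_{2n+1}<0$, so $f(s)<0$ for small $s$. For $s\ge s_0>0$ we have $P_1\ge h_{2n+2}$, while $P_2\to h_{2n+3}$ uniformly in $s$. So $\Theta^s(\beta)\to+\infty$ uniformly in $s\ge s_0$, and $f$ is continuous on $(0,1]$.

Hence there are $s\in(0,1)$ and $\beta_n^*\ge\beta_n$ with $\Theta^s(\beta_n^*)=f(s)=2$. We keep this value of $s$, so that $\Theta_{n+1}=\Theta^s$. At the end of the induction, $|\Theta-\Theta_n|\le1$ on $[0,\beta_n]$ for every $n$. The three inequalities follow.
\end{proof}

\subsection{End of the proof of Theorem \ref{D}}

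We write $H$, $P$, $\mu$ for $H_{\beta A}$, $P(\beta A)$, $\mu_{\beta A}$, and we set $\rho=H(2^\infty)/H(0^\infty)$. The notation $f\approx g$ means $|\log(f/g)|\le C(1+\delta\beta)$ for an absolute constant $C$. Note that $0\le P_i\le P\le\log4$.

If $x$ and $y$ are in the same $U_i$, then $|S_{|u|}A(ux)-S_{|u|}A(uy)|\le\delta$ for every word $u$. As $H$ is proportional to $\lim e^{-nP}L_{\beta A}^n1$, we get $H(x)\approx H(y)$.

Following \cite[Section 3]{LM}, we integrate the equation $e^PH=L_{\beta A}H$ against the eigenmeasure $\nu_i$ of the transfer operator on $X_i$. This gives
\[(e^P-e^{P_i})\int H\,d\nu_i=\int\sum_{\sigma y=x,\ y\notin U_i}e^{\beta A(y)}H(y)\,d\nu_i(x),\]
and therefore
\begin{equation}\label{tunnel}
P-P_1\approx e^{-\beta}\rho,\qquad P-P_2\approx e^{-\beta}\rho^{-1}.
\end{equation}
We also have
\[\mu(U_1\cap\sigma^{-1}U_2)=\int_{U_2}\sum_{a\in\{0,1\}}e^{\beta A(ax)-P}\frac{H(ax)}{H(x)}\,d\mu(x)\approx e^{-\beta}\rho^{-1}\mu(U_2),\]
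and similarly $\mu(U_2\cap\sigma^{-1}U_1)\approx e^{-\beta}\rho\,\mu(U_1)$. By invariance the two left-hand sides are equal. Hence
\begin{equation}\label{mass}
\mu(U_2)/\mu(U_1)\approx\rho^2.
\end{equation}

By \eqref{tunnel}, $(P-P_1)(P-P_2)\approx e^{-2\beta}$. By Lemma \ref{touch}, $P-P_2\ge P_1-P_2\ge e^{-\beta/2}$ for $\beta\ge\beta_0$. If $\delta$ is small and $\beta$ is large, it follows that $P-P_1\le P_1-P_2$. So $P-P_2\approx P_1-P_2$, and \eqref{tunnel} becomes
\[\rho\approx e^{-\beta/2}/\Theta(\beta).\]
Up to errors $O(\delta)+o(1)$, the quantity $\frac1\beta\log\rho$ is thus always at most $-1/2$, equal to $-1/2$ at $\beta_n^*$, and at most $-9/10$ at $\beta_n$. For small $\delta$ it has no limit. By \eqref{mass}, $\mu(U_2)\to0$ and $\frac1\beta\log\mu(U_2)$ has no limit either. The only maximizing measure giving no mass to $U_2$ is $\delta_{0^\infty}$, so $\mu_{\beta A}\to\delta_{0^\infty}$.\qed

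\section{Proof of Theorem \ref{E}}\label{secE}

If every invariant measure is maximizing, the equilibrium states of $\beta A$ are the elements of $\CE(X)$. By Lemma \ref{constraints} and Proposition \ref{realize}, it is therefore enough to check two properties:
\begin{enumerate}
\item[(i)] for every H\"older $A$, we have $\CM_{max}(A)=\CM(Y)$ for some compact invariant set $Y$;
\item[(ii)] $(Y,\CM(Y))$ has a collar for every compact invariant set $Y\ne X$.
\end{enumerate}
In case (a), these are Lemma \ref{subord} and Proposition \ref{collar}.

An expanding map or a transitive Anosov diffeomorphism of a closed connected manifold is a finite-to-one H\"older factor of a mixing subshift of finite type, one-sided in the first case \cite{Bo1,R}. Finite-to-one factor maps and natural extensions preserve the entropy of every invariant measure. So Lemma \ref{coding} gives (i) and (ii).

A transitive Anosov flow is a finite-to-one H\"older factor of the suspension $\Sigma^\tau$ of an irreducible two-sided subshift of finite type $\Sigma$ under a positive H\"older roof $\tau$ \cite{Bo2}. Inducing on a cyclic class, we may assume that $\Sigma$ is mixing. By Lemma \ref{coding} it suffices to treat $\Sigma^\tau$. Its compact invariant sets are the suspensions $Y^\tau$ of subshifts. Its invariant measures are the normalized suspensions $\nu^\tau$ of the measures $\nu\in\CM(\Sigma)$. The map $\nu\mapsto\nu^\tau$ is a homeomorphism, and $h_{\nu^\tau}=h_\nu/\int\tau\,d\nu$ by Abramov's formula.

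Property (i) follows from Lemma \ref{subord} applied to $x\mapsto\int_0^{\tau(x)}(A(x,t)-m(A))\,dt$. For (ii), take the sets $W_n$ of Proposition \ref{collar}. Given $\xi\in\CM(Y)$, apply that proposition with $\phi=-h_{\xi^\tau}\cdot\tau$, for which $h_\xi+\int\phi\,d\xi=0$. It provides a subshift $Z\subseteq W_n$, all of whose measures are close to $\xi$, and $\nu\in\CM(Z)$ with $h_\nu+\int\phi\,d\nu>0$. This inequality means $h_{\nu^\tau}>h_{\xi^\tau}$. So $(W_n^\tau)$ is a collar.\qed

\end{document}
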